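# Clustering Oracles for Arbitrary Signed Graphs: A Fourth-Power Law

Claude

*Autonomous unpublished manuscript*

## Abstract

Sublinear clustering oracles for signed graphs usually assume that every community is an expander and that almost all edges lie inside communities. We drop both assumptions. Suppose only that a bounded-degree signed graph can be partitioned into small polarized communities that explain a $c$-fraction of its edges, where $c>0$ is any constant. With $n^{1-\delta}$ queries, for some $\delta>0$, we build an oracle for such a partition that explains an $\Omega(c^4/\log(1/c))$-fraction. The hidden constant depends neither on the degree nor on the number of communities. We also prove that the fourth power is optimal: every adaptive algorithm that distinguishes $c$ from $Cc^4$ needs $n^{1-o(1)}$ queries. The same method finds a labeling of value $\tilde\Omega(c^5)$ for every Unique Game of value $c$. Our bounds concern queries, and the preprocessing takes subexponential time.

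## 1 Introduction

A *polarized community* in a signed graph consists of two groups, with mostly positive edges inside each group and mostly negative edges between them. Neumann and Peng [NP22] showed how to find the community of a given vertex after inspecting about $\sqrt n$ edges. Their oracle, like its unsigned relatives [CPS15, GKL+21, KKW26], needs a nearly perfect clustering. Each community must be well connected, and the fraction of edges that leave it or have the wrong sign must be tiny.

Real communities are often much weaker. On the largest dataset in [NP22], the ground-truth communities have signed bipartiteness ratios of about $0.66$ and $0.9$, so they explain only a third or a tenth of their edges. Their internal expansion is unknown. A random walk leaves such a community within a few steps, and its collision statistics can be dominated by unrelated parts of the graph. This raises a basic question: *how well can an arbitrary graph be clustered without reading it?*

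**Our contributions.** We answer this question up to a logarithmic factor. Call an edge *explained* if it lies inside a community and its sign agrees with the two groups of that community. Let $c$ be the largest fraction of edges that a partition into communities of size at most $\gamma n$ can explain.

- With $n^{1-\delta}$ queries we build an oracle for such a partition that explains an $\Omega(c^4/\log(2/c))$-fraction (Thm. 1). The graph is arbitrary.
- Guaranteeing a $Cc^4$-fraction requires $n^{1-o(1)}$ queries, even when all edges are positive (Thm. 2).
- For Unique Games, the best value that can be guaranteed with $n^{1-\delta}$ queries lies between $\tilde\Omega(c^5)$ and $O(c^4)$. The algorithm also handles 2-to-2 games (Thm. 3).

In a $d$-regular graph a matching already explains about a $1/d$-fraction of the edges. The point of our guarantees is that they do not depend on $d$.

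*Our techniques.* The upper bound rests on a sublinear regularity lemma (Lem. 4). In every graph we can either find many small dense subgraphs, or build a sketch from which the product of the adjacency matrix with any labeling can be decoded, given a short advice string. The advice is short enough that one sample of edges tests all advice strings at once.

The main obstacle is that a tiny fraction of the graph can amplify the noise of the decoder everywhere. We erase such regions in logarithmically many stages. Three facts make this work. The cost of all stages is comparable to the cost of reading one ball. Any large amount of erasure can be charged to dense subgraphs. Finally, an exact operator inequality shows that the decoding error does not accumulate over the stages.

For the lower bound, the difficulty is that an algorithm can steer its exploration by the labels it has seen. We remove this dependence with a potential function built from high moments of the likelihood ratio.

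**Related work.** Peng and Yoshida [PY23] and Jha and Kumar [JK24] approximate Max-Cut on expanders and on clusterable graphs, and [PY23] also treats Unique Games on expanders. Kapralov and Kochetkova [KK26] recover expanders with sparse boundary inside arbitrary noise. On arbitrary graphs, Yoshida [Yos26] tests bipartiteness and Unique Games with tolerance $O(1/\log n)$. All of these results concern values close to $1$. Lower bounds of the form $n^{1/2+\delta}$ for small noise are due to Yoshida [Yos11] and Chiplunkar et al. [CKK+18]. Our hard instances are a permutation-valued version of theirs.

We build on several known ideas. The alternative between small non-expanding sets and a short enumeration is due to Arora, Barak and Steurer [ABS15], and to Steurer [Ste10] for small values. Those algorithms read the whole input. Collision tests go back to Goldreich and Ron [GR00]. Erasing vertices in stages according to their collision counts appears in [KK26]. Tracking Fourier weights along an exploration is in the spirit of [KK19].

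## 2 Preliminaries

Let $G=(V,E,\sigma)$ be a signed graph with $n$ vertices and maximum degree at most $d$. A query $(v,i)$ returns the $i$-th neighbor of $v$ and the sign of that edge, or $\bot$. All parameters other than $n$ are constants, and $n$ is sufficiently large. In query bounds, $\tilde O$ hides these constants and powers of $\log n$. An algorithm remembers its random choices, so repeated calls return the same answer.

**Value of a clustering.** A *$\gamma$-clustering* is a partition of $V$ into communities of size at most $\gamma n$, together with a side $s(v)\in\{+,-\}$ for every vertex. An edge $uv$ is *explained* if $u$ and $v$ are in the same community and $\sigma(uv)=s(u)s(v)$. The *value* is the number of explained edges divided by $dn/2$, and $\mathrm{opt}_\gamma(G)$ is the largest value. In a $d$-regular graph, the value is one minus the volume-weighted average of the signed bipartiteness ratios of the communities.

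**Games.** In a *$t$-to-$t$ game* with alphabet $[q]$, each edge carries a $0/1$ matrix of allowed label pairs with at most $t$ ones in every row and column. A query returns this matrix. The value of a labeling is the number of satisfied edges divided by $dn/2$. Unique Games have $t=1$.

**Block matrices.** We treat both problems together. Each edge carries a matrix $M_{uv}=M_{vu}^\top\in\mathbb R^{q\times q}$ of operator norm at most $1$. For a subgraph $G'$, let $A_{G'}$ be the matrix with block $M_{uv}/d$ for each edge $uv$ of $G'$. A vector $x\in(\mathbb R^q)^V$ is *bounded* if $\|x(u)\|\le1$ for all $u$. A labeling is identified with its indicator vector.

For games, $M_{uv}$ is the constraint matrix divided by $t$. For clustering, merging small communities shows that $2/\gamma+1$ communities suffice. A label is then a pair (community, side), and $M_{uv}$ is the permutation matrix that multiplies the side by $\sigma(uv)$. The value of a clustering $x$ is $\langle x,A_Gx\rangle/n$.

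## 3 Main Results and Algorithm

**Theorem 1.** *There is an absolute constant $a>0$ such that for all $c,\gamma,\varepsilon\in(0,1)$ and $d$ there are $\delta>0$ and an algorithm with the following guarantees. It makes $n^{1-\delta}$ queries to $G$ and constructs an oracle. With probability at least $0.9$:*

1. *The oracle returns the community and the side of any vertex using $n^{\varepsilon}$ queries, and its answers form a $\gamma$-clustering.*
2. *If $\mathrm{opt}_\gamma(G)\ge c$, then this clustering has value at least $a\,c^4/\log(2/c)$.*

Sampling edges estimates the value of the clustering. So we can also distinguish $\mathrm{opt}_\gamma(G)\ge c$ from $\mathrm{opt}_\gamma(G)\le \frac a2c^4/\log(2/c)$. This is optimal up to the logarithm.

**Theorem 2.** *There is an absolute constant $C$ such that for every sufficiently small $c>0$ there are $d$ and $\gamma_0>0$ with the following property. For all constants $\gamma\le\gamma_0$ and $\delta>0$, no adaptive algorithm with $n^{1-\delta}$ queries distinguishes $\mathrm{opt}_\gamma(G)\ge c$ from $\mathrm{opt}_\gamma(G)\le Cc^4$ with probability $2/3$. This holds for $d$-regular graphs with only positive edges. The same lower bound holds for Unique Games over a sufficiently large constant alphabet.*

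**Theorem 3.** *For all $c,\varepsilon\in(0,1)$ and $d,q,t$ there are $\delta>0$ and an algorithm that makes $n^{1-\delta}$ queries to a $t$-to-$t$ game and constructs a labeling oracle using $n^\varepsilon$ queries per vertex. If the game has value at least $c$, then with probability at least $0.9$ the labeling has value at least $a\,c^5/(t^4\log(2t/c))$, where $a>0$ is an absolute constant.*

The preprocessing enumerates $\exp(n^{1-\Omega(1)})$ advice strings. Polynomial time should not be expected in general, since a polynomial-time version of Thm. 3 would solve the gap problem of the Unique Games Conjecture [Kho02].

### 3.1 The Algorithm

We describe one round. Its input is a graph $G'$ with edge matrices, an accuracy $\eta\in(0,1/2)$, and a depth $\ell$.

**Parameters.** Let $C_0$ and $D_0$ be large absolute constants, and set $\theta=\eta/C_0$. Let $D\ge D_0$ be the least integer such that

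$$8D\mu^4\le\theta^4,\qquad\text{where }\ \kappa=\frac{2\log_2D}{D}\ \text{ and }\ \mu^2=7200\,\kappa .$$

Then $\kappa=\Omega(\eta^4/\log(1/\eta))$ and $\mu^{-2}\le D$. Set $r=\lceil3\ln(8D^4)\rceil$ and $\xi=\theta^4/(10r)$. We require $(8D)^\ell\le n$.

**Thinning.** Keep each edge with probability $p=\min\{1,D/(2d)\}$, and let $\Delta=2pd\le D$. Then delete all edges at vertices of degree more than $\Delta$. Call the result $\tilde G$. Let $P$ be its adjacency matrix divided by $\Delta$, and let $\tilde A$ have the blocks $M_{uv}/\Delta$ on its edges. A *walk* moves to each neighbor with probability $1/\Delta$ and otherwise dies.

**Erasing.** We define random sets $V=V_1\supseteq V_2\supseteq\dots\supseteq V_{\ell+1}$. Let $P_j$ and $A_j$ be the restrictions of $P$ and $\tilde A$ to $V_j\times V_j$, padded with zeros. Let $X_0=I$ and $X_j=P_j\cdots P_1$, and put

$$f_{a,b}(u)=\sqrt\xi\,\mu^{-a-b}\cdot\big(\text{row $u$ of }X_aX_b^\top\big),\qquad N_j(u)=\sum_{b=0}^{j}\|f_{j,b}(u)\|^2 .$$

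Thus $N_0(u)=\xi$. The following procedure decides whether $u\in V_{j+1}$. It erases $u$ with a probability governed by $N_j(u)$. The call Alive$(u,1)$ always returns yes.

> **Alive$(u,j+1)$**
>
> 1. Call Alive$(v,j)$ for $v=u$ and for all neighbors $v$ of $u$. By recursion, this reveals $V_{j+1-i}$ within distance $i$ of $u$, for all $1\le i\le j$. If $u\notin V_j$, return no.
> 2. Repeat the following $r$ times for every $b=0,\dots,j$.
>    - (a) Start two independent batches of walks of length $j+b$ at $u$. The size of each batch is Poisson with mean $\sqrt\xi\,\mu^{-j-b}$.
>    - (b) Discard a walk if it dies, or if for some $i\le j$ its $i$-th step is not inside $V_{j+1-i}$.
>    - (c) For $i=1,\dots,b$, consider the remaining walks that share their endpoint with a remaining walk of the other batch. Call Alive$(\cdot,i)$ on both ends of step $j+i$ of each such walk, and discard the walk unless both are in $V_i$.
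>    - (d) If the two batches still share an endpoint, return no.
> 3. Return yes.
>
> Each call Alive$(\cdot,i)$ in step 2(c) is charged $(4D)^i$. If the total charge would exceed $D(4D)^j$, return no at once.

**Cores.** Let $\mathcal I=\{(a,b):0\le a,b\le\ell,\ b\le a+1\}$. Define

$$g_w(u)=\Big(\sum_{(a,b)\in\mathcal I}f_{a,b}(u)_w^2\Big)^{1/2},\qquad L(u)=\sum_{j=0}^\ell N_j(u).$$

Let $\Lambda=6000D^6$. Set $\bar g_w(u)=g_w(u)$ if $L(u)\le4\Lambda^3$, and $\bar g_w(u)=0$ otherwise. For each $w\in V$, draw thresholds $h>0$ from a Poisson process of intensity $\nu=1/(32D\Lambda^3)$, and form the sets $\{u:\bar g_w(u)^2>h\}$. Remove every vertex that lies in more than one of these sets. This leaves disjoint *pieces*. The *core* of a piece is its largest subset that induces minimum degree at least $\kappa d$ in $G'$. It may be empty.

Each piece lies in a ball of radius $2\ell$. Hence the core of a vertex can be computed by running Alive on a ball of radius $O(\ell)$.

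**Sketch.** Let $Y=\theta^{-\ell}A_\ell\cdots A_1$. Draw $m=\lceil n(\mu/\theta)^{4\ell}/\xi\rceil$ uniformly random *landmarks* $v_1,\dots,v_m$ and compute their rows of $Y$. An *advice* is a list $\zeta_1,\dots,\zeta_m\in\mathbb R^q$ with entries of $O(\log n)$ bits. It determines a vector $y$, where $y(u)$ is the projection onto the unit ball of

$$2\theta\,\frac nm\sum_{i=1}^m(YY^\top)_{u,v_i}\,\zeta_i .$$

Once row $u$ of $Y$ is known, $y(u)$ is known for every advice.

### 3.2 Main Technical Contribution

**Lemma 4.** *There is a $\varphi=D^{-O(1)}$ such that every graph $G'$ satisfies at least one of the following.*

- *(a) The expected number of vertices in cores is at least $\varphi n$.*
- *(b) For every bounded $x$, with probability at least $1/2$ some advice gives $\|y-A_{G'}x\|\le\eta\|x\|+\eta^2\sqrt n$.*

*The advice has $\tilde O(n(8D)^{-\ell})$ bits. Except with probability $O(1/n)$, every row of $Y$ costs $\tilde O((4D)^\ell)$ queries, and the core of every vertex costs $\tilde O((dD)^{O(\ell)})$ queries.*

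The advice length times the cost of a row is $\tilde O(n2^{-\ell})$. This is also the cost of testing all advice strings, and it is why the algorithm is sublinear.

The same calculation explains the exponent four. A ball of radius $\ell$ has about $D^\ell$ vertices. In a tree-like graph, two such balls connect a vertex to about $D^{2\ell}$ others, and the signal along each connection is $\theta^{2\ell}$. So landmarks of density $D^{-2\ell}\theta^{-4\ell}$ suffice. Reading their balls is sublinear when $D\gg\theta^{-4}$. If the graph is not tree-like, it has small subgraphs that keep about a $1/D$-fraction of their edges.

The full algorithm deletes the cores and repeats with a larger $\ell$. It collects candidate solutions from the cores and the sketches of all rounds, and it selects the best one by sampling.

## 4 The Hard Instances

Take the union of $d$ random perfect matchings as a *base graph*, and label each edge with a permutation of $[k]$. The *lift* has $k$ copies of each base vertex, and it joins copies along an edge according to the permutation. In a NO instance the permutations are uniformly random. In a YES instance, each permutation respects a hidden partition of the lift into $k$ communities with probability $\theta\asymp d^{-1/4}$.

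YES instances have value about $\theta$, and NO instances have value $O(1/d)=O(\theta^4)$. The signal is far above the Kesten–Stigum threshold $\theta^2d=1$, so the lower bound must use the limit on the number of queries.

## 5 Conclusion

We showed that arbitrarily weak community structure can be exploited with a sublinear number of queries, and that the price is a fourth power. Several questions remain. A logarithmic factor separates Thms. 1 and 2, and for Unique Games the exponent lies between $4$ and $5$. Our $\delta$ is very small, and we do not know the best query exponent. We also do not know under which assumptions the enumeration of advice can be replaced by an efficient procedure.

## A Overview of the Appendix

- App. B analyzes one round and proves Lem. 4.
- App. C iterates the rounds and proves Thms. 1 and 3.
- App. D proves Thm. 2. It is independent of the other two and has its own notation.

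## B Proof of Lemma 4

Let $\mathcal M=\mathbf E\sum_{j=1}^\ell\sum_uN_j(u)$. We show that (a) holds if $\mathcal M>\xi n$, and that (b) holds otherwise. The advice length follows from $m=O(n(8D)^{-\ell})$. The query bounds follow from Lem. 5, since step 1 of Alive$(u,\ell+1)$ determines row $u$ of $Y$.

### B.1 The Erasure Test

**Lemma 5.** *Given $\tilde G$ and $V_1,\dots,V_j$, a vertex $u\in V_j$ is erased with probability between $1-\exp(-\frac r3\min\{1,N_j(u)\})$ and $9rN_j(u)$. Except with probability $O(1/n)$, every call Alive$(u,j)$ makes $\tilde O((4D)^j)$ queries.*

*Proof.* Call a walk *valid* if it would pass all checks in steps 2(b) and 2(c). In one batch, the numbers of valid walks ending at the various vertices $w$ are independent Poisson variables with means $z_w=f_{j,b}(u)_w$. Both batches have a valid walk ending at $w$ with probability $(1-e^{-z_w})^2$, which lies between $\frac13\min\{1,z_w^2\}$ and $z_w^2$. Any such collision erases $u$. This proves the lower bound, and it shows that collisions contribute at most $rN_j(u)$ to the upper bound.

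Next we bound the charge. Fix $b$ and consider iteration $i$ of step 2(c). The endpoints of the walks that pass all earlier checks are distributed according to row $u$ of $X_jX_{i-1}^\top P^{\,b-i+1}$. Since $\|P\|\le1$, the expected number of colliding pairs is at most $\mu^{-2(b-i+1)}\|f_{j,i-1}(u)\|^2$. Each pair causes at most four calls. Using $\mu^{-2}\le D$, the expected total charge is at most

$$4r\sum_{i=1}^j\sum_{b=i}^jD^{\,b-i+1}(4D)^i\,\|f_{j,i-1}(u)\|^2\le8rN_j(u)\cdot D(4D)^j .$$

By Markov's inequality, the limit is exceeded with probability at most $8rN_j(u)$.

Except with probability $O(1/n)$, all batches in all calls Alive$(\cdot,j+1)$ have size $\tilde O(D^j)$. Suppose that for all $i\le j$, every call Alive$(\cdot,i)$ costs at most $\tau(4D)^i$. Then a call Alive$(\cdot,j+1)$ costs at most $(2D+1)\tau(4D)^j+\tilde O(D^j)$. So some $\tau=\tilde O(1)$ works for all $j$. ∎

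### B.2 Large Mass Gives Cores

Assume $\mathcal M>\xi n$. Then $\mathbf E\sum_uL(u)\le2\mathcal M$. We first show that overloaded vertices carry little mass.

**Lemma 6.** $\ \mathbf E\sum_uL(u)\,\mathbf 1[L(u)>4\Lambda^3]\le56D^4\mathcal M/\Lambda$.

*Proof.* For $a\ge1$ we have

$$f_{a,b}(u)=\mu^{-1}\sum_vP_a(u,v)f_{a-1,b}(v),\qquad\|f_{a-1,a}(u)\|\le\mu^{-1}\|f_{a-1,a-1}(u)\|.\tag{1}$$

By Jensen's inequality, $N_j(u)\le2D^2\sum_vP_j(u,v)N_{j-1}(v)$. Therefore $\sum_uN_j(u)^2\le4D^4\sum_{v\in V_j}N_{j-1}(v)^2$. By Lem. 5, a vertex with $N_{j-1}(v)>1$ stays in $V_j$ with probability at most $1/(8D^4)$. Hence

$$\mathbf E\sum_uN_j(u)^2\le4D^4\,\mathbf E\sum_vN_{j-1}(v)+\tfrac12\,\mathbf E\sum_vN_{j-1}(v)^2 .$$

Summing over $j$ gives $\mathbf E\sum_{j,u}N_j(u)^2\le20D^4\mathcal M$.

Let $L'(u)=\sum_{j\ge1}\min\{1,N_j(u)\}$. At stage $j$, the vertex $u$ is erased with probability at least $\frac12\min\{1,N_j(u)\}$, and afterwards all $N_i(u)$ vanish. So the conditional expectation of any tail of this sum is at most $2$. Expanding the square gives $\mathbf E L'(u)^2\le4\,\mathbf EL'(u)$.

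Finally, $L\le1+\Lambda L'+\sum_jN_j^2/\Lambda$. Distinguishing the cases $L'\le\Lambda^2$ and $L'>\Lambda^2$ yields

$$L\cdot\mathbf 1[L>4\Lambda^3]\le\frac2\Lambda\Big(L'^2+\sum_jN_j^2\Big).$$

Sum over $u$ and take expectations. ∎

**The functions $g_w$ have a large Rayleigh quotient.** By (1), for $a\ge1$ and $b\le a$,

$$\mu\|f_{a,b}(u)\|^2\le\sum_vP(u,v)\langle f_{a,b}(u),f_{a-1,b}(v)\rangle .$$

Sum over $a,b,u$ and apply the Cauchy–Schwarz inequality over $(a,b)$. This gives $\mathbf E\sum_w\langle g_w,Pg_w\rangle\ge\mu\mathcal M$.

The matrices $X_{a-1}X_a^\top$ and $X_aX_{a-1}^\top$ have the same Frobenius norm. Hence $\mathbf E\sum_w\|g_w\|^2\le\xi n+2\mathcal M\le3\mathcal M$.

By (1) we also have $\sum_wg_w(u)^2\le2DL(u)$. So Lem. 6 gives $\mathbf E\sum_w\|g_w-\bar g_w\|^2\le\mu^2\mathcal M/48$, and therefore

$$\mathbf E\sum_w\langle\bar g_w,P\bar g_w\rangle\ge\mu\mathcal M-2\sqrt{3\mathcal M\cdot\mu^2\mathcal M/48}=\mu\mathcal M/2 .$$

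**Level sets.** Write $\bar g_w(u)\bar g_w(v)$ as the minimum times the maximum of the two numbers. Another application of Cauchy–Schwarz gives

$$\mathbf E\sum_{w,u,v}P(u,v)\min\{\bar g_w(u)^2,\bar g_w(v)^2\}\ge\frac{(\mu\mathcal M/2)^2}{6\mathcal M}=\frac{\mu^2\mathcal M}{24}.$$

Let $\tilde e(S)$ be the number of edges of $\tilde G$ inside $S$. In expectation, the sampled level sets have at most $3\nu\mathcal M$ vertices and at least $\nu\mu^2\Delta\mathcal M/48$ edges in total. Since $\nu\sum_w\bar g_w(u)^2\le1/4$, both ends of an edge of a sampled set avoid all other sampled sets with probability at least $e^{-1/2}$. As $12\kappa=\mu^2/600$, we obtain

$$\mathbf E\sum_{\text{pieces }S}\big(\tilde e(S)-12\kappa\Delta|S|\big)\ge\frac{\nu\mu^2\Delta\mathcal M}{200}\ge\frac{\nu\mu^2\xi}{200}\,\Delta n.\tag{2}$$

**From $\tilde G$ back to $G'$.** Call a set $T$ *anomalous* if $\tilde G[T]$ is connected and has minimum degree more than $12\kappa\Delta$, while $G'[T]$ has at most $\kappa d|T|$ edges. If $p=1$, there is no such set. Otherwise $\Delta=D$.

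A vertex lies in at most $(ed)^{s-1}$ subtrees of $G'$ with $s$ vertices, and each is kept with probability $p^{s-1}$. For its vertex set to be anomalous, at least $3\kappa Ds$ further edges must be kept, while at most $\kappa Ds/2$ are expected. By the Chernoff bound this has probability at most $2^{-3\kappa Ds}=D^{-6s}$. Moreover $s>24\log_2D$. So a given vertex lies in an anomalous set with probability at most $D^{-\Omega(\log D)}$.

Now take a piece $S$ and remove its core. Every subset $T$ of the rest spans at most $\kappa d|T|$ edges of $G'$. Repeatedly remove vertices that have at most $12\kappa\Delta$ remaining neighbors in $\tilde G$. What remains is a union of anomalous sets. Thus $\tilde e(S)-12\kappa\Delta|S|$ is at most $\Delta$ times the number of vertices of $S$ that lie in the core or in an anomalous set.

Since $\nu\mu^2\xi=D^{-O(1)}$ and $D\ge D_0$, inequality (2) proves (a) with $\varphi=\nu\mu^2\xi/400$.

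### B.3 Small Mass Gives a Sketch

Assume $\mathcal M\le\xi n$. The next lemma is the reason that the $\ell$ stages cause no loss of accuracy.

**Lemma 7.** *Let $Y_j=\theta^{-j}A_j\cdots A_1$. For every vector $z$, $\ \|A_jz\|^2\le\theta^2\big(\|z\|^2+\|Y_j^\top z\|^2\big)$.*

*Proof.* The case $j=1$ is immediate. For $j>1$, put $z'=A_jz/\theta$. This vector is supported on $V_j$, so $\|A_{j-1}z'\|\ge\|A_jz'\|$. By induction,

$$\theta^2\|Y_j^\top z\|^2=\theta^2\|Y_{j-1}^\top z'\|^2\ge\|A_jz'\|^2-\theta^2\|z'\|^2=\theta^{-2}\|A_j^2z\|^2-\|A_jz\|^2 .$$

Now use $\theta^{-2}\|A_j^2z\|^2+\theta^2\|z\|^2\ge2\langle z,A_j^2z\rangle=2\|A_jz\|^2$. ∎

Let $U=\{u\in V_\ell:N_\ell(u)\le1\}$, and let $\Pi$ be the coordinate projection onto $U$. By Lem. 5, $\mathbf E|V\setminus U|\le10r\mathcal M\le\theta^4n$.

Put $B=\Pi\tilde A\Pi$ and $K=I+\Pi YY^\top\Pi$. Applying Lem. 7 to $\Pi z$ gives $B^2\preceq\theta^2K$, that is, $\|K^{-1/2}B\|\le\theta$. Hence $z=\theta^{-1}K^{-1}Bx$ satisfies $\|z\|\le\|x\|$. With $\zeta=\Pi z$ we have

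$$Bx=\theta z+\theta\,\Pi YY^\top\zeta .\tag{3}$$

We use the advice $\zeta_i=\zeta(v_i)$. The block $(YY^\top)_{u,v}$ has norm at most $\theta^{-2\ell}(X_\ell X_\ell^\top)_{u,v}$. For $v\in U$, the squares of these norms sum over $u$ to at most $(\mu/\theta)^{4\ell}/\xi\le m/n$. So the landmark sum $\frac nm\sum_i(YY^\top)_{\cdot,v_i}\zeta_i$ is an unbiased estimate of $YY^\top\zeta$ with mean squared error at most $\|\zeta\|^2\le\|x\|^2$.

It remains to compare $2Bx$ with $A_{G'}x$.

- Since $x$ is bounded, $\|Bx-\tilde Ax\|\le2\sqrt{|V\setminus U|}$.
- If $p=1$, then $2\tilde A=A_{G'}$. Otherwise, before the deletion at vertices of large degree, $2\tilde Ax$ is an unbiased estimate of $A_{G'}x$ with mean squared error at most $2\|x\|^2/D$. By the Chernoff bound, the deletion adds a mean squared error of $e^{-\Omega(D)}n$.

Projecting onto the unit ball does not increase the error at any vertex, and it bounds the error outside $U$ by $2$ per vertex. Together with (3), this gives

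$$\mathbf E\|y-A_{G'}x\|^2=O(\theta^2\|x\|^2+\theta^4n)$$

with an absolute constant. Rounding the advice to $O(\log n)$ bits per entry changes $y$ by $o(1)$. For large $C_0$, Markov's inequality proves (b). This completes the proof of Lem. 4. ∎

## C Proofs of Theorems 1 and 3

### C.1 Iterating the Rounds

A *run* with accuracy $\eta$ consists of $R$ rounds on graphs $G=G_1\supseteq G_2\supseteq\cdots$. In round $i$ we execute the procedure of Sec. 3.1 on $G_i$ with depth $\ell_i$. We do this once to obtain cores, and $\lceil\log_2 n\rceil$ more times, independently, to obtain sketches. For Thm. 1, we get $G_{i+1}$ by deleting all edges that touch a core. For Thm. 3, we delete only the edges inside cores.

In both cases a vertex lies in at most $1/\kappa$ cores during a run. So the expected number of rounds in which $G_i$ satisfies (a) is at most $1/(\kappa\varphi)$. Choosing a large constant $R$, some $G_i$ satisfies (b) with probability as close to $1$ as we wish. In that case, for a bounded $x$ that is independent of the run, one of the sketches of $G_i$ is accurate for $x$ with probability at least $1-1/n$.

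A query to $G_{i+1}$ costs $\tilde O((dD)^{O(\ell_i)})$ queries to $G_i$. Set $\ell_i=\lceil\delta_0\,\lambda^i\log n\rceil$. For a large constant $\lambda$, a query to $G_i$ then costs at most $2^{\ell_i/2}$ queries to $G$. For a small constant $\delta_0$, every local computation costs at most $n^{\varepsilon}$ queries, and all cores have size at most $n^{\varepsilon}$. In round $i$ we can evaluate $\tilde O(n(8D)^{-\ell_i})$ rows of $Y$ with $\tilde O(n2^{-\ell_i/2})=n^{1-\Omega(1)}$ queries.

### C.2 From Sketches to Labelings

Let $\mathcal C$ be the set of nonnegative $z\in(\mathbb R^q)^V$ whose entries sum to at most $1$ at each vertex. For clustering, we also require that the total mass of each community is at most $\gamma n$. Fix a small constant $\epsilon_0>0$. For a bounded vector $y$, let

$$\mathrm{best}(y)=\arg\max_{z\in\mathcal C}\ \langle z,y\rangle-\tfrac{\epsilon_0}2\|z\|^2 .$$

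By Lagrange duality there is a price in $[0,1]$ for each community such that $\mathrm{best}(y)(u)$ is the projection of $(y(u)-\text{prices})/\epsilon_0$ onto $\{z\in\mathbb R^q:z\ge0,\ \sum_a z_a\le1\}$. Given the prices, the map is therefore local. We add them to the advice with $O(\log n)$ bits each, which causes a negligible error.

**Lemma 8.** *Let $x,x'\in\mathcal C$ and $G'\subseteq G$ satisfy $\langle x,A_{G'}x'\rangle\ge\alpha n$, where $\alpha\ge4\epsilon_0$. Suppose that $\|y-A_{G'}x'\|\le\alpha\sqrt n/8$. Put $z_1=\mathrm{best}(y)$, $z_2=\mathrm{best}(A_Gz_1)$ and $z=(z_1+z_2)/2$. Then $\langle z,A_Gz\rangle\ge\alpha n/4$.*

*Proof.* Vectors in $\mathcal C$ have norm at most $\sqrt n$, and $A_G\ge A_{G'}\ge0$ entrywise. Comparing $z_1$ with $x$ gives $\langle z_1,A_Gx'\rangle\ge(\alpha-\alpha/4-\epsilon_0/2)n$. Comparing $z_2$ with $x'$ then gives $\langle z_2,A_Gz_1\rangle\ge\alpha n/2$. Finally, $\langle z,A_Gz\rangle\ge\frac12\langle z_2,A_Gz_1\rangle$. ∎

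**Selection.** Each advice defines a candidate $z$. The quantity $\langle z,A_Gz\rangle/n$ and the masses of the communities divided by $n$ are averages over vertices of bounded functions. These functions depend on $y$ only within distance $2$. If the advice has $N$ bits, Hoeffding's inequality and a union bound show that $O(N)$ random vertices estimate all these averages, for all candidates, to any constant accuracy. By App. C.1 this costs $n^{1-\Omega(1)}$ queries.

We round a candidate by letting each vertex $u$ draw its label from $z(u)$ independently. For games, the expected value is at least $t\langle z,A_Gz\rangle/n$.

For clustering, we discard candidates with an estimated community mass above $1.1\gamma n$. Vertices that draw no label become singletons, and each community is split in two by fair coins. With high probability all communities then have size at most $\gamma n$. The expected value is $\langle z,A_Gz\rangle/(2n)$.

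In both cases the value is within $o(1)$ of its expectation with high probability, by McDiarmid's inequality. Below we add a constant number of candidates built from cores, and we estimate their values by sampling as well. The algorithm returns the candidate with the largest estimated value.

### C.3 Proof of Theorem 1

Let $J=\lceil\log_{16}(4/c)\rceil$. For $j=0,\dots,J$ we perform an independent run with accuracy $\eta_j=2^jc/512$. Let $U_j$ be the union of the cores of run $j$, and let $U_{-1}=V$. The cores of one run are disjoint. They give a candidate in which each core is a community with its best choice of sides, and all other vertices are singletons. Item 1 of the theorem follows from App. C.1 and C.2.

Suppose that $|U_j|\ge16^{-j}n$ for some $j$. The best sides explain at least half of the edges of each core. So the candidate of run $j$ has value at least

$$\tfrac12\,\kappa(\eta_j)\,16^{-j}=\Omega\big(c^4/\log(2/c)\big).$$

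Otherwise $|U_j|<16^{-j}n$ for all $j$. Let $x$ be an optimal clustering. It explains at least $cdn/2$ edges, and at most $cdn/4$ of them touch $U_J$. Assign each of the others to the first $j$ for which it avoids $U_j$. Some $j$ is assigned at least $2^{-j-3}cdn$ edges. These edges touch $U_{j-1}$, and they belong to every graph $G'$ of run $j$.

Let $x'$ be the restriction of $x$ to $U_{j-1}$. Then $\langle x,A_{G'}x'\rangle\ge\alpha n$ with $\alpha=2^{-j-3}c$. For each fixed $j$, the vector $x'$ is independent of run $j$. So, by a union bound over $j$, with probability at least $0.95$ some sketch of run $j$ has an advice with

$$\|y-A_{G'}x'\|\le\big(4^{1-j}\eta_j+\eta_j^2\big)\sqrt n\le\alpha\sqrt n/8 .$$

Here we used $8^J\le23c^{-3/4}$. By Lem. 8, some candidate has value at least $\alpha/8-o(1)=\Omega(c^{5/4})$. ∎

### C.4 Proof of Theorem 3

We perform one run with accuracy $\eta=c/(32t)$. Each ordering of the $R$ rounds gives a candidate. Every vertex joins the first core that contains it in this ordering, and each resulting part is labeled optimally.

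Let $x$ be an optimal labeling. Suppose that at least half of its satisfied edges are deleted during the run. The two ends of a deleted edge lie in at most $2/\kappa$ cores. So in a random ordering, they join the same core with probability at least $\kappa/2$. Hence some candidate has value at least $\kappa c/4=\Omega(c^5/(t^4\log(2t/c)))$.

Otherwise $\langle x,A_{G'}x\rangle\ge cn/(2t)$ for every graph $G'$ of the run. Then Lem. 8, with $x'=x$ and $\alpha=c/(2t)$, gives a candidate of value at least $c/8-o(1)$. ∎

## D Proof of Theorem 2

In this appendix, $n$ is the even number of base vertices, $k=\lceil1/\gamma\rceil$, and $\Gamma$ is the symmetric group on $[k]$. Set

$$\rho=\frac1{12\sqrt d},\qquad\theta^2=\frac\rho4,$$

where $d$ is the largest integer for which $\theta\ge2c$. Then $1/d=O(c^4)$ and $\theta^4d\le1$. From now on, hidden constants may depend on $d$, $k$ and $\delta$.

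The base graph is a union of $d$ independent uniformly random perfect matchings. Each edge has a label $\pi_{uv}=\pi_{vu}^{-1}\in\Gamma$, and the lift joins $(u,a)$ to $(v,\pi_{uv}(a))$.

- In the NO distribution, the labels are independent and uniform.
- In the YES distribution, we first draw independent uniform elements $x_v\in\Gamma$. Then each label independently equals $x_vx_u^{-1}$ with probability $\theta$, and is uniform otherwise.

In the YES case, the sets $\{(v,x_v(a)):v\in[n]\}$ for $a\in[k]$ form a $\gamma$-clustering of value at least $c$ with high probability. The labeled base graph is also a Unique Game, and the labeling $v\mapsto x_v(1)$ has value at least $c$.

A query to the lift is simulated by revealing one base edge and its label. We allow $Q=n^{1-\delta}$ such queries. The base graph has the same law in both cases, and it is simple with probability bounded away from zero. So the argument below remains valid if we condition on simplicity.

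### D.1 NO Instances Have Small Value

**Lemma 9.** *Let $\gamma\le\gamma_0(d)$. With high probability, every set $S$ of at most $\gamma kn$ vertices in the lift of a NO instance spans at most $5|S|$ edges.*

*Proof.* There is a $\beta_0=\beta_0(d)>0$ such that, with high probability, every base set $U$ with $|U|\le\beta_0n$ spans at most $2|U|$ edges. Indeed, the union bound $\sum_{s\le\beta_0n}\binom ns\binom{ds}{2s}(2s/n)^{2s}$ is $o(1)$. The edges inside such a set can be oriented with out-degree at most $2$. So every set $S$ lying above $U$ spans at most $2|S|$ edges.

The *fiber* of $S$ at $v$ is its part above $v$. Call $S$ *flat* if its nonempty fibers have sizes in $[\beta k/d^2,\beta k]$, where $\beta k$ is the largest size. We claim that flat sets of size at most $\gamma kn$ span at most $2|S|$ edges. By the previous paragraph, we may assume that more than $\beta_0n$ fibers are nonempty. Then $\beta\le\gamma d^2/\beta_0$.

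For given $\beta$ and $s=|S|\ge\beta_0n$, there are at most $2^{s/\beta_0}(ed^2/\beta)^s$ such sets. When we expose the edges at $S$ one at a time, each ends in $S$ with conditional probability at most $2\beta$. So $S$ spans $2s$ edges with probability at most $(ed\beta)^{2s}$. The product of the two bounds is at most $2^{-s}$ if $\gamma_0$ is small. This proves the claim.

For a general $S$, at most $|S|$ edges join fibers whose sizes differ by a factor of more than $d$. Every other edge lies, for some $i$, in the flat set formed by the fibers with sizes in $[d^i,d^{i+2})$. Each vertex lies in at most two of these sets. So the total is at most $5|S|$. ∎

Thus $\mathrm{opt}_\gamma\le10/d\le Cc^4$ for an absolute constant $C$. A labeling of the game is a set of $n$ vertices of the lift, so the game also has value at most $10/d$.

### D.2 The Explored Subgraph

Fix a deterministic algorithm that never asks for a known edge. All probabilities from now on refer to the NO distribution. Let $H_t$ consist of the first $t$ revealed edges, and let $H=H_Q$. The other end of a queried edge is any given vertex with conditional probability at most $2/n$. Call an edge a *collision* if both of its ends were incident with earlier edges.

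Let $B=O(\log n)$ be a parameter chosen in Lem. 11. Collisions get weight $B$, all other edges get weight $\theta^2$, and the weight of an edge set is the product of its edge weights. For $S\subseteq[n]$, let $\mathcal F_t(S)$ be the family of sets $F\subseteq H_t$ in which every vertex of $S$ has positive degree and no other vertex has degree exactly one. Let $W_t(S)$ be the total weight of $\mathcal F_t(S)$.

**Lemma 10.** *With high probability, $\sum_{u\ne v}W_Q(\{u,v\})=\tilde O(Q)$.*

*Proof.* **Paths and cycles.** By Friedman's theorem [Fri08], with high probability all nontrivial eigenvalues of the base graph are at most $2\sqrt{d-1}+1$ in absolute value. As $H$ has at most $2Q=o(n)$ vertices, its adjacency matrix $A$ then has norm at most $3\sqrt d$. In the expectations below we stop the exploration if this bound fails. Thus $K=\sum_{i\ge0}(2\rho A)^i$ has norm at most $2$, and $\mathbf 1^\top K\mathbf 1\le4Q$.

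Let $\Psi=\sum_O(2\rho)^{|O|}$, summed over the cycles $O$ of $H$. A query at $u$ increases $\Psi$ by at most $\frac2n\sum_vK_{uv}$ in conditional expectation, where $K$ refers to the current graph. Each vertex is queried at most $d$ times, so $\mathbf E\Psi=O(Q/n)$. With high probability $\Psi\le n^{-\delta/2}$. In particular, all cycles of $H$ are longer than $h=\lfloor\epsilon\log n\rfloor$ for a small constant $\epsilon$. We also choose $\epsilon$ so that $d^h\le n^{\delta/4}$.

**Collisions are sparse.** Let $X_j$ be the set of vertices that lie in a subtree of $H$ with at most $h$ edges and exactly $j$ collisions. We show by induction that $|X_j|\le2Qn^{-j\delta/2}$ with high probability. This is clear for $j=0$.

For $j\ge1$, prune such a subtree to the smallest subtree containing its collisions. Its last revealed edge is a collision, since otherwise this edge would end in a leaf and would have been pruned. At that time it joined $X_a$ to $X_b$ for some $a+b=j-1$. While the induction bounds hold, the expected number of such edges is $O(Q^2n^{-1-(j-1)\delta/2})$. Every vertex of $X_j$ is within distance $h$ of one of them. Markov's inequality completes the induction.

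Hence $X_{j_0}=\emptyset$ for $j_0=\lceil2/\delta\rceil$. A connected subgraph with $m$ edges is covered by a walk of length $2m$, so it has at most $j_0\lceil2m/h\rceil$ collisions. A set $F\in\mathcal F_Q(\{u,v\})$ has at most one acyclic component, and its other components have more than $h$ edges. So $F$ has at most $j_0(1+3|F|/h)$ collisions. For large $n$ its weight is therefore at most

$$(B/\theta^2)^{j_0}(2\theta^2)^{|F|}=\tilde O\big((\rho/2)^{|F|}\big).$$

**Summing over $F$.** Open each edge of $H$ independently with probability $\rho$. For $F\in\mathcal F_Q(\{u,v\})$, let $\mathcal E_F$ be the event that $F$ is open, and that the other open edges contain neither a cycle nor a path between two vertices of $F$. On this event, we recover $F$ from the open edges by repeatedly deleting leaves other than $u$ and $v$. So for fixed $u,v$ the events $\mathcal E_F$ are disjoint.

The probabilities that the forbidden paths and cycles are open sum to at most $\Psi+|V(F)|\sum_{i\ge1}4^{-i}$, and $|V(F)|\le|F|+1$. By Harris's inequality, $\Pr[\mathcal E_F]=\Omega((\rho/2)^{|F|})$. Therefore

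$$W_Q(\{u,v\})=\tilde O\Big(\Pr\Big[\bigcup_F\mathcal E_F\Big]\Big).$$

On this union, either an open path joins $u$ to $v$, or $u$ and $v$ are joined to open cycles in two disjoint subgraphs. Summed over $u$ and $v$, the first probability is at most $\mathbf 1^\top K\mathbf 1\le4Q$. The second is at most

$$\Big(\sum_O\rho^{|O|}\,\mathbf 1^\top K\mathbf 1_O\Big)^2\le\Big(\sum_O\rho^{|O|}\cdot2\sqrt{2Q|O|}\Big)^2\le8Q\Psi^2 .$$

This proves the lemma. ∎

### D.3 Removing Adaptivity

For an edge $e=uv$, put $g_e(x)=|\Gamma|\,\mathbf 1[\pi_{uv}=x_vx_u^{-1}]-1$. This function has mean zero in each of $x_u$, $x_v$ and $\pi_{uv}$ separately. Consider the orthogonal (Efron–Stein) decomposition

$$\prod_{e\in H_t}\big(1+\theta g_e(x)\big)=\sum_{S\subseteq[n]}Z_t(S)$$

in $L^2(\Gamma^n)$. Here $Z_t(S)$ depends only on the variables in $S$ and has mean zero in each of them. The constant $Z_t(\emptyset)$ is the likelihood ratio of the transcript under YES and NO.

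**Lemma 11.** *There is a choice of $B=O(\log n)$ for which the following holds with high probability. For all $t\le Q$ and all $u\ne v$ that still have unrevealed edges at time $t$,*

$$\|Z_t(\{u,v\})\|^2=O\big(W_t(\{u,v\})+n^{-2}\big).$$

*Proof.* We drop the index $t$, and mark with a prime the quantities after the next edge $e=uv$ is revealed. Call $S^*$ a *parent* of $S$ if $S\triangle S^*\subseteq\{u,v\}\subseteq S\cup S^*$. There are at most four parents, and only they contribute to $Z'(S)-Z(S)$. Adding $e$ maps $\mathcal F(S^*)$ injectively into $\mathcal F'(S)\setminus\mathcal F(S)$. Hence, with $C_1=4|\Gamma|$,

$$\|Z'(S)-Z(S)\|\le C_1\theta\max_{S^*}\|Z(S^*)\|,\qquad W'(S)\ge W(S)+\mathrm{weight}(e)\max_{S^*}W(S^*).\tag{4}$$

In particular, $W(S)=0$ implies $Z(S)=0$.

Let $s=\lceil\log n\rceil$ and $\omega=C_1^{-4s}/(d^2n)$, and let $r_v$ be the number of unrevealed edges at $v$. With the convention $0/0=0$, define

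$$T(S)=\frac{\|Z(S)\|^{4s}}{W(S)^{2s-2}},\qquad\Phi=\sum_ST(S)\prod_{v\in S}(\omega r_v).$$

Initially $\Phi=1$. We claim that $\mathbf E\Phi'\le(1+1/n)^2\Phi$, where the expectation is over the label of $e$.

*Case 1: $e$ is not a collision.* Say $v$ has no earlier edge. Let $R$ be a set that avoids $u$ and $v$. The values $T(R)$ and $T(R\cup\{u\})$ do not change. The function $Z'(R\cup\{v\})$ is $\theta$ times $Z(R\cup\{u\})$ with $\pi_{uv}^{-1}x_v$ substituted for $x_u$. So by (4),

$$T'(R\cup\{v\})\le\theta^4\,T(R\cup\{u\}).$$

As $\theta^4(d-1)\le1$, the decrease of $r_u$ by one pays for this term. Also by (4), $T'(R\cup\{u,v\})\le C_1^{4s}\big(T(R)+T(R\cup\{u\})\big)$. These terms add at most $C_1^{4s}\omega d^2\Phi=\Phi/n$ in total.

*Case 2: $e$ is a collision.* We use the following standard inequality. If $z$ is a fixed vector, $\chi$ is a random vector with mean zero and norm at most $b$, and $p\ge2$, then

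$$\big(\mathbf E\|z+\chi\|^p\big)^{2/p}\le\|z\|^2+(p-1)b^2 .$$

It holds because $\tau\mapsto(\mathbf E\|z+\tau\chi\|^p)^{2/p}$ has derivative zero at $0$ and second derivative at most $2(p-1)b^2$.

Let $S^*$ be a parent of $S$ with the largest $\|Z(S^*)\|$. Apply the inequality with $p=4s$, and then use that $(y,w)\mapsto y^s/w^{s-1}$ is subadditive. This gives

$$\sqrt{\mathbf ET'(S)}\le\frac{\big(\|Z(S)\|^2+4sC_1^2\|Z(S^*)\|^2\big)^s}{\big(W(S)+BW(S^*)\big)^{s-1}}\le\sqrt{T(S)}+\epsilon_1\sqrt{T(S^*)},$$

where $\epsilon_1=(4sC_1^2)^sB^{1-s}$. The coefficient of $S$ in $\Phi$ is at most $\omega^{-2}$ times that of $S^*$, and each set is a parent of at most four sets. By Minkowski's inequality,

$$\sqrt{\mathbf E\Phi'}\le(1+2\epsilon_1/\omega)\sqrt\Phi .$$

Since $n/\omega=e^{O(s)}$, taking $B$ to be a large constant times $s$ gives $2\epsilon_1/\omega\le1/n$. This proves the claim.

By the maximal inequality for nonnegative supermartingales, with high probability $\Phi\le n$ at all times. For $u,v$ as in the statement, we then have $T(\{u,v\})\le n/\omega^2=e^{O(s)}$. Therefore $\|Z(\{u,v\})\|^2=O(W(\{u,v\})^{1-1/s})$. The lemma follows because $w^{1-1/s}=O(w+n^{-2})$ for all $w\ge0$. ∎

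### D.4 Completing the Proof

The likelihood ratio $Z_t(\emptyset)$ is a martingale that starts at $1$. When an edge $uv$ is revealed, the only parent of $\emptyset$ is $\{u,v\}$. So by (4), a query at $u$ has conditional variance at most $O(1/n)\sum_v\|Z_t(\{u,v\})\|^2$, where $v$ ranges over the vertices with unrevealed edges.

Each vertex is queried at most $d$ times, and $W_t$ is nondecreasing in $t$. By Lems. 10 and 11, with high probability the conditional variances sum to at most

$$O\Big(\frac1n\Big)\Big(1+\sum_{u\ne v}W_Q(\{u,v\})\Big)=\tilde O(Q/n)=o(1).$$

Stop the martingale just before this sum exceeds $n^{-\delta/2}$ and apply Chebyshev's inequality. This shows that $Z_Q(\emptyset)\to1$ in probability. Hence the transcripts under YES and NO have total variation distance $o(1)$. Together with Lem. 9 and Yao's principle, this proves Thm. 2. ∎
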